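\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Hom}{\operatorname{\mathsf{Hom}}}
\newcommand{\sHom}{\operatorname{\underline{\mathsf{Hom}}}}
\newcommand{\RHom}{\operatorname{\mathbf{R}\mathsf{Hom}}}
\newcommand{\End}{\operatorname{\mathsf{End}}}
\newcommand{\Ext}{\operatorname{\mathsf{Ext}}}
\newcommand{\Tor}{\operatorname{\mathsf{Tor}}}
\newcommand{\Ker}{\operatorname{\mathsf{Ker}}}
\newcommand{\Coker}{\operatorname{\mathsf{Coker}}}
\newcommand{\Cone}{\operatorname{\mathsf{Cone}}}
\newcommand{\md}{\operatorname{\mathsf{mod}}}
\newcommand{\per}{\operatorname{\mathsf{per}}}
\newcommand{\add}{\operatorname{\mathsf{add}}}
\newcommand{\rad}{\operatorname{\mathsf{rad}}}
\newcommand{\Tr}{\operatorname{\mathsf{Tr}}}
\newcommand{\tr}{\operatorname{\mathsf{tr}}}
\newcommand{\Jac}{\operatorname{\mathsf{Jac}}}
\newcommand{\HH}{\mathsf{HH}}
\newcommand{\HC}{\mathsf{HC}}
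\newcommand{\BB}{\mathsf{B}}
\newcommand{\ten}{\otimes}
\newcommand{\lten}{\otimes^{\mathbf{L}}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Db}{\mathcal{D}^{\rm b}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\La}{\Lambda}
\newcommand{\tLa}{\widetilde{\Lambda}}
\newcommand{\Ga}{\Gamma}
\newcommand{\mm}{\mathfrak{m}}

\newtheorem{thma}{Theorem}[section]
\newtheorem{lema}[thma]{Lemma}
\newtheorem{prop}[thma]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[thma]{Remark}
\theoremstyle{definition}
\newtheorem{dfa}[thma]{Definition}

\title[Recognizing generalized cluster categories]{A Hochschild class which recognizes generalized cluster categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a cluster-tilting object $T$ in a $\Hom$-finite algebraic 2-Calabi-Yau triangulated category $\Cc$ we attach a class in the third Hochschild homology of $\End(T)$. We prove that the algebra and the class determine $\Cc$. No Calabi-Yau structure on an enhancement is assumed. This contains the recognition theorem of Amiot, Reiten and Todorov, and extends it to the ungraded case. In characteristic zero, if the class is killed by Connes' operator and $\End(T)$ is isomorphic to the 3-preprojective algebra of an algebra $A$ of global dimension at most 2, then $\Cc$ is the generalized cluster category of $A$. Still in characteristic zero, but with no condition on the class, $\End(T)$ is Jacobian whenever it is positively graded. Finally, we give uncountably many inequivalent categories $\Cc$ over the complex numbers which share the same algebra $\End(T)$.
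\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be an algebraically closed field. Let $\Cc$ be a $\Hom$-finite algebraic triangulated $k$-category which is 2-Calabi-Yau (2-CY), in the sense that $D\Hom_\Cc(X,Y)\simeq\Hom_\Cc(Y,X[2])$ functorially. Given a cluster-tilting object $T$, one would like to recover $\Cc$ from the finite dimensional algebra $\La=\End_\Cc(T)$. Keller and Reiten achieved this for hereditary $\La$ \cite{KR2}. Amiot then constructed generalized cluster categories $\Cc_A$ and $\Cc_{(Q,W)}$ from algebras $A$ of global dimension at most 2 and from quivers with potential \cite{A1}. She asked whether, in characteristic zero, $\La$ is always Jacobian and $\Cc$ is always of the form $\Cc_{(Q,W)}$ \cite[Question 2.20]{A2}.

A recognition theorem for the categories $\Cc_A$ is due to Amiot, Reiten and Todorov \cite[Theorem 3.1]{ART}. Its hypotheses bear on a $\Hom$-finite Frobenius category $\Ee$ with stable category $\Cc$: the algebra $\End_\Ee(T)$ has to be frozen Jacobian and has to carry a special grading. These authors also pointed out that it was unknown whether $\La$ alone determines $\Cc$.

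Much has been learnt since. When $T[2]\simeq T$, the algebra $\La$ is self-injective and it does determine $\Cc$, by work of Jasso and Muro \cite{JM}. In general $\Cc$ is recovered from the truncated derived endomorphism algebra $\Ga$ of $T$ \cite{KaY,T,H}, and Tomonaga has shown that $\Ga$ is a twisted Ginzburg algebra \cite{T}. Suppose that the characteristic is zero and that an enhancement of $\Cc$ has a right Calabi-Yau structure, that is, Serre duality lifts to cyclic homology. Then $\Cc$ is of the form $\Cc_{(Q,W)}$, by results of Keller--Liu \cite{KL} and Tomonaga \cite{T} which rely on \cite{VdB}. Among complex Ginzburg algebras, Hua and Zhou showed that $\Ga$ is determined by $\La$ and the class of $W$ in $\HH_0(\La)$ \cite{HZ}; see \cite{P} for an application to the categories $\Cc_A$. Under the triangulated 2-CY hypothesis alone, $\La$ is known to be Jacobian when it is monomial and the characteristic is zero \cite{GE}, and it need not be Jacobian in positive characteristic \cite{La}.

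Here we use only the triangulated 2-CY hypothesis to construct from $\Ga$ a \emph{fundamental class} $y$ in the finite dimensional space $\HH_3(\La)$. Our main result says that, in any characteristic, \emph{the pair $(\La,y)$ determines $\Cc$} (Theorem~\ref{main}). Thus $\Ga$, whose homology is infinite dimensional, is replaced by a single vector. In the situation of \cite{ART} the class is easy to compute. We obtain their theorem, and a version of it which keeps only the first of their four conditions (Theorem~\ref{frozen}).

In characteristic zero we can go further. Call $y$ \emph{closed} if Connes' operator annihilates it. This is so in the situation of \cite{ART}, and also whenever Serre duality lifts to an isomorphism of dg bimodules, with no lift to cyclic homology. The second half of Theorem~\ref{main} says that if $y$ is closed and $\La$ is suitably graded, then $\La$ alone determines $\Cc$. In particular an isomorphism of ungraded algebras $\La\simeq\Pi_3(A)$ then forces $\Cc\simeq\Cc_A$. In the presence of a right Calabi-Yau structure one could reach this conclusion through \cite{T} and \cite{HZ}; the point here is that one equation in $\HH_4(\La)$ is enough.

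We also obtain results on Amiot's questions as they were originally posed (Theorem~\ref{amiot}). Every positively graded $\La$ is Jacobian, and $\Cc$ is of the form $\Cc_{(Q,W)}$ as soon as $y$ vanishes in the cyclic homology $\HC_3(\La)$. We do not settle these questions in general, and we do not know whether a closed fundamental class always exists.

The question left open in \cite{ART} has a negative answer. Over any uncountable $k$ there are uncountably many inequivalent categories $\Cc_{(Q,W)}$ with the same Jacobian algebra, on a quiver with six vertices and no loops or 2-cycles (Theorem~\ref{counter}). So some datum beyond $\La$ is necessary.

\medskip

Section 1 gathers what we need on cluster-tilting objects, dg algebras and Hochschild homology. In section 2 we define the fundamental class, describe it in terms of relations, and give criteria for it to be closed.

The main theorem is proved in section 3. We first show that $y$ determines a two-term truncation of $\Ga$, then that this truncation determines $\Ga$, and last we move $y$ by automorphisms of $\La$.

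Section 4 contains the applications to quivers with potential. Section 5 treats two examples: one where $\La$ determines $\Cc$ unconditionally, and the family where it does not.

\subsection*{Notations}
Categories and functors are $k$-linear, and $D=\Hom_k(-,k)$. A \emph{2-CY category} is a $\Hom$-finite Krull-Schmidt algebraic triangulated category with a functorial isomorphism as above. Cluster-tilting objects and finite dimensional algebras are basic. Modules are right modules, and $\md\La$ is the category of finite dimensional ones. We identify bimodules with modules over the enveloping algebra $\La^e$ and put $(-)^\vee=\Hom_{\La^e}(-,\La^e)$. For a dg algebra $\Ga$, we write $\per\Ga$ for the perfect derived category and $\Db\Ga$ for the subcategory of $\Dd\Ga$ of objects with finite dimensional total homology. Paths are composed like maps, $s$ and $t$ denote source and target, $\mm$ is the arrow ideal of $kQ$, and $S_i$ is the simple module at the vertex $i$. Potentials are finite linear combinations of cycles of length at least 3, and $\Jac(Q,W)$ is the complete Jacobian algebra.

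\section{Background}

\subsection{Cluster-tilting objects}

An object $T=T_1\oplus\dots\oplus T_n$ of a 2-CY category $\Cc$ is \emph{cluster-tilting} if $\add T=\{X\mid\Hom_\Cc(T,X[1])=0\}$. Every object is then the cone of a morphism in $\add T$ \cite{KR1}. By \cite{IY}, each indecomposable summand $T_i$ lies in triangles
\begin{equation}\label{AR}
X\to E\xrightarrow{p}T_i\to X[1],\qquad T_i\xrightarrow{u}E'\xrightarrow{q}X\to T_i[1],
\end{equation}
where $p$ is minimal right almost split in $\add T$ and $q$ is a minimal right $\add T$-approximation.

\subsection{Generalized cluster categories}

\begin{dfa}
A \emph{model} over a finite dimensional algebra $\La$ is a dg algebra $\Ga$ in degrees $\leq0$, with an identification $H^0\Ga=\La$, such that for every $N\in\md\La$ we have $N\in\per\Ga$, $\Ext^p_\Ga(N,\Ga)=0$ for $p\neq3$, and $\Ext^3_\Ga(N,\Ga)\simeq DN$ as left $\La$-modules, functorially in $N$. We put $\Cc_\Ga=\per\Ga/\Db\Ga$.
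\end{dfa}

Each $H^n\Ga$ is finite dimensional. Indeed, if $\tau_{>n}\Ga$ lies in $\Db\Ga$, then $\tau_{\leq n}\Ga$ is perfect, so its top homology is finitely generated over $\La$. For $N,N'\in\md\La$ we have
\begin{equation}\label{duality}
\begin{gathered}
\RHom_\Ga(N,N')\simeq N'\lten_\Ga DN[-3],\\
\Ext^3_\Ga(N,N')\simeq N'\ten_\La DN\simeq D\Hom_\La(N',N),
\end{gathered}
\end{equation}
the second line being functorial in both variables.

The next statement is known, see \cite{KaY}, \cite[Theorems A and B]{T} and \cite{H}. We include a proof because we need formula \eqref{H2}.

\begin{prop}\label{model}
\begin{itemize}
\item[(a)] Let $T$ be a cluster-tilting object in a 2-CY category $\Cc$, and let $R$ be its dg endomorphism algebra in some enhancement. Then $\Ga=\tau_{\leq0}R$ is a model over $\La=\End_\Cc(T)$, and there is a triangle equivalence $\Cc_\Ga\simeq\Cc$ taking $\Ga$ to $T$.
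\item[(b)] Any model $\Ga$ is quasi-isomorphic to the truncation $\tau_{\leq 0}$ of its dg endomorphism algebra in $\Cc_\Ga$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Identify $\Cc$ with $\per R$. A triangle $X\to Y\to Z\to X[1]$ of $\Cc$ yields a triangle
\[\Cone(\tau_{\leq0}X\to\tau_{\leq0}Y)\to\tau_{\leq0}Z\to\Coker(H^0Y\to H^0Z)\to\]
of $\Dd\Ga$. If $X,Y\in\add T$, the cokernel vanishes. So for every $Z\in\Cc$ the module $\tau_{\leq0}Z$ is the cone of a map in $\add\Ga$, and $\tau_{\leq0}Z\lten_\Ga R\simeq Z$. Now take for $Y\to Z$ a projective presentation of $N\in\md\La$. We find that $N$ is an iterated extension of objects of $\add\Ga[j]$ with $0\leq j\leq3$, and that $N\lten_\Ga R=0$. Hence $\Ext_\Ga^p(N,\Ga)=0$ for $p>3$, and $\RHom_\Ga(N,R)=0$. As $H^1R=0$, there is a triangle $\Ga\to R\to\tau_{\geq2}R\to\Ga[1]$. It shows that $\Ext^p_\Ga(N,\Ga)=0$ for $p<3$ and that
\begin{equation}\label{H2}
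\Ext^3_\Ga(N,\Ga)\simeq\Hom_\La(N,\Hom_\Cc(T,T[2])).
\end{equation}
Since $\Hom_\Cc(T,T[2])\simeq D\La$ as bimodules, $\Ga$ is a model.

The space $\Hom_{\Cc_\Ga}(\Ga,\Ga[n])$ is the colimit of $H^nY$ over all maps $\Ga\to Y$ with cone in $\Db\Ga$. The map $\Ga\to R$ extends uniquely to such a $Y$, and $Y$ is compact. So the maps $\Ga\to\tau_{\leq m}R$ are cofinal and the colimit is $H^nR$. Thus $-\lten_\Ga R$ induces the equivalence.

(b) If $C\in\Db\Ga$, then $\Hom(\tau_{\leq1}C,\Ga[1])=0$. So in the colimit above, the maps whose cone lies in degrees $\geq2$ are cofinal. For $n\leq0$ the colimit is therefore $H^n\Ga$.
\end{proof}

A dg algebra $\Ga$ is \emph{bimodule 3-CY} if $\Ga\in\per\Ga^e$ and $\RHom_{\Ga^e}(\Ga,\Ga^e)[3]\simeq\Ga$. If moreover it lies in degrees $\leq0$ and $H^0\Ga$ is finite dimensional, it is a model \cite[Lemma 4.1]{K1}. This applies to the derived 3-preprojective algebra $\mathbf{\Pi}_3(A)$ of a finite dimensional algebra $A$ of global dimension at most 2, provided $\Pi_3(A)=H^0\mathbf{\Pi}_3(A)$ is finite dimensional \cite{K2}. In this case $\Cc_\Ga$ is the generalized cluster category $\Cc_A$ \cite{A1}.

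The Ginzburg algebra $G(Q,W)$ is obtained from $kQ$ by adding a reverse arrow $a^*$ of degree $-1$ for each arrow $a$ and a loop $t_i$ of degree $-2$ at each vertex, with
\[da^*=\partial_aW,\qquad dt_i=\textstyle\sum_ae_i[a,a^*]e_i.\]
If $\Jac(Q,W)$ is finite dimensional, the completion $\widehat G(Q,W)$ is a model over it, and the associated category $\Cc_{(Q,W)}$ is 2-CY with cluster-tilting object $\widehat G(Q,W)$, see \cite{A1} and the appendix of \cite{KY}.

A frozen quiver with potential $(\widetilde Q,\widetilde W,F)$ comes with a set $F_0$ of frozen vertices, and $F_1$ denotes the set of arrows between them. We define $G(\widetilde Q,\widetilde W,F)$ in the same way, adding $a^*$ only for $a\notin F_1$ and $t_i$ only for $i\notin F_0$. Its $H^0$ is the frozen Jacobian algebra. Its quotient by the frozen idempotents is $G(Q,W)$, where $(Q,W)$ is obtained by deleting $F_0$.

\subsection{Hochschild homology}\label{hoch}

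Let $G$ be a dg path algebra with finitely many vertices and with arrows in degrees $\leq0$. Let $l=U_0$ be the span of the vertices, $U_p$ the span of the arrows of degree $1-p$, and $U=\bigoplus_{p\geq1}U_p$. The cone of $G\ten_lU\ten_lG\to G\ten_lG$ is a cofibrant resolution of the bimodule $G$. So, given a morphism from $G$ to an algebra $\La$, the object $\La\lten_G\La$ is represented by a complex of projective bimodules
\[P(G)\quad\text{with}\quad P_p(G)=\La\ten_lU_p\ten_l\La .\]
Its differential sends $a\in U_1$ to $a\ten1-1\ten a$. For $p\geq2$ it sends $u\in U_p$ to the sum of the $v\ten u'\ten w$, over all ways of writing a term of $du$ as $vu'w$ with $u'$ an arrow in $U_{p-1}$. For a $\La$-bimodule $Y$ we have
\[\HH^*(G,Y)=H^*\Hom_{\La^e}(P(G),Y),\qquad\HH_*(G,Y)=H_*(Y\ten_{\La^e}P(G)),\]
and $P(G)\to\La$ induces the natural map $\HH_*(G,\La)\to\HH_*(\La)$. Recall that $\HH^*(G,\Hom_k(N,N'))=\Ext^*_G(N,N')$.

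We write $\BB:\HH_n\to\HH_{n+1}$ for Connes' operator, and use two standard facts.

\medskip
(F1) A derivation $\xi$ of $\La$ acts on $\HH_*(\La)$ by $\BB\iota_\xi+\iota_\xi\BB$, where $\iota_\xi$ is, up to sign, the cap product with the class of $\xi$ in $\HH^1(\La)$ \cite[4.1]{Lo}.

\medskip
(F2) Let $\nabla:G\to G\ten_lU\ten_lG$ be the universal derivation. If $x\in G^{-2}$ and $dx\in[G,G]$, then $\nabla x$ defines a class in $\HH_3(G)$. In characteristic zero these classes form the kernel of $\HH_3(G)\to\HC_3(G)$. This follows from Connes' exact sequence, since $G/(l+[G,G])$ computes reduced cyclic homology and $\nabla$ induces the connecting map \cite{FT,CQ}.

\section{A useful homology class}

In this section we attach a class in $\HH_3(\La)$ to each model over $\La$ (subsection 2.2), compute it for potentials (subsection 2.3), and show that it is often closed (subsection 2.4).

\subsection{Basic setup}

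Write $\La=kQ/I$ with $I$ admissible, and put $K=I/I^2$. There is an exact sequence of bimodules
\[0\to K\to P_1\to P_0\to\La\to0,\qquad P_0=\La\ten_l\La,\quad P_1=\La\ten_lkQ_1\ten_l\La,\]
which gives a minimal projective presentation of $\La$. The transpose $\Tr\La=\Coker(P_0^\vee\to P_1^\vee)$ has generators $a^*$ for $a\in Q_1$ and the relation $\sum_a[a,a^*]=0$. It has no nonzero projective summand. Consequently:

\medskip
$(*)$ A map $\Tr\La\to Y$ which factors through a projective bimodule has its image in $\rad Y$.

\medskip
We have $\Hom_{\La^e}(\Tr\La,Y)=\Ker(P_1\ten_{\La^e}Y\to P_0\ten_{\La^e}Y)$, and this induces a functorial isomorphism \cite{AB}
\begin{equation}\label{AB}
\sHom_{\La^e}(\Tr\La,Y)\simeq\Tor_1^{\La^e}(\La,Y),
\end{equation}
where maps are taken modulo those factoring through projectives. In particular $\HH_3(\La)=\sHom_{\La^e}(\Tr\La,K)$.

A map $\Tr\La\to K$ is given by a family $r=(r_a)_{a\in Q_1}$ with
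\[r_a\in e_{s(a)}Ie_{t(a)}\quad\text{and}\quad\textstyle\sum_a[a,r_a]\in I^2.\]
We call such a family \emph{almost closed}, after the almost closed 1-forms of Behrend \cite{Be}, and denote its class by $[r]\in\HH_3(\La)$. We say that $r$ is \emph{complete} if the map is onto, that is, if the $r_a$ span $I/(\mm I+I\mm)$. By $(*)$ this depends only on $[r]$.

Any dg algebra in degrees $\leq0$ with $H^0=\La$ is quasi-isomorphic to a dg path algebra whose degree zero part is $kQ$. To see this, replace it by the truncated endomorphism algebra of a direct sum of cofibrant modules representing its indecomposable summands, lift the arrows of $Q$, and adjoin arrows of negative degree one degree at a time. We then say that the dg algebra is \emph{resolved}.

\subsection{Construction of the fundamental class}

Let $\Ga$ be a resolved model over $\La$. Put $N_\Ga=\Coker(P_3(\Ga)\to P_2(\Ga))$. The differential induces a surjection $\pi_\Ga:N_\Ga\to K$.

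\begin{lema}\label{complex}
The complex $P(\Ga)$ is the direct sum of a contractible complex in homological degrees $\geq2$ and a complex
\[P=(P_3\to P_2\to P_1\to P_0)\]
of finitely generated projective bimodules with radical differentials. We have $H^2(P^\vee)=0$ and $H^3(P^\vee)\simeq\La$.
\end{lema}

\begin{proof}
As $\La^e$ is finite dimensional, $P(\Ga)$ is the sum of a contractible complex and a complex $P$ with radical differentials. The last two differentials of $P(\Ga)$ are radical because $I\subset\mm^2$, so the contractible summand vanishes in degrees 0 and 1. For simple modules $S$ and $S'$ we have $\Hom_{\La^e}(P_p,\Hom_k(S,S'))=\Ext^p_\Ga(S,S')$. This space is finite dimensional, and it is zero for $p>3$ by \eqref{duality}.

Since $\La\ten_k\La=\Hom_k(D\La,\La)$, we have $H^p(P^\vee)=\Ext^p_\Ga(D\La,\La)$. By \eqref{duality} this is the bimodule $\La$ for $p=3$, and it is $H^{-1}(\La\lten_\Ga\La)=H_1(P)=0$ for $p=2$.
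\end{proof}

By the lemma, $\HH_3(\Ga,Y)=\Hom_{\La^e}(H^3(P^\vee),Y)$ for every bimodule $Y$.

\begin{dfa}
An \emph{orientation} of $\Ga$ is an element $\eta\in\HH_3(\Ga,\La)$ which is an isomorphism $H^3(P^\vee)\to\La$. Its image in $\HH_3(\La)$ is a \emph{fundamental class} of $\Ga$. A fundamental class of a pair $(\Cc,T)$ is one of a model given by Proposition~\ref{model}(a).
\end{dfa}

By Nakayama's lemma, $\eta$ is an orientation exactly when its image in
\[\HH_3(\Ga,\La/\rad\La)=\textstyle\bigoplus_i\Tor_3^\Ga(S_i,DS_i)\simeq k^{Q_0}\]
has no zero component. So the definition does not depend on the presentation of $\La$ or on the resolution of $\Ga$. Every model has a fundamental class, unique up to a central unit of $\La$.

\begin{prop}\label{relations}
We have $P_3\simeq P_0^\vee$ and $P_2\simeq P_1^\vee$. For each fundamental class $y$ of $\Ga$ there is an isomorphism $N_\Ga\simeq\Tr\La$ which turns $\pi_\Ga$ into a complete almost closed family $r$ with $[r]=y$.
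\end{prop}

\begin{proof}
Let $y$ come from $\eta$. By Lemma~\ref{complex}, $P_2^\vee\to P_3^\vee\xrightarrow{\eta}\La$ is a minimal projective presentation, so we may identify it with $P_1\to P_0\to\La$. Then $P_3\to P_2$ becomes the map $P_0^\vee\to P_1^\vee$ which sends the generator $t_i$ at the vertex $i$ to $\sum_ae_i[a,a^*]e_i$. Moreover $N_\Ga=\Tr\La$ and $\eta=\sum_ie_i\ten t_i$.

The morphism $P\to\La$ factors as
\[P\to(N_\Ga\to P_1\to P_0)\to(K\to P_1\to P_0)\simeq\La.\]
Hence $y$ is the image under $\pi_\Ga$ of the class of $\eta$ in $\Tor_1^{\La^e}(\La,\Tr\La)$. In the double complex $(P_1\to P_0)\ten_{\La^e}(P_0^\vee\to P_1^\vee)$, the identities of $P_0$ and $P_1$ combine to a cycle. So under \eqref{AB} the class of $\eta$ corresponds to the identity of $\Tr\La$, up to a universal sign which we absorb into \eqref{AB}. We conclude by functoriality.
\end{proof}

\subsection{The class of a potential}

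Let $W$ be a potential on $Q$ with all $\partial_aW$ in $I$. Then $\partial W=(\partial_aW)_a$ is almost closed, since $\sum_a[a,\partial_aW]=0$. We put $y_W=[\partial W]$. By the computation just made, $y_W$ is the image of $\sum_ie_i\ten t_i\in\HH_3(G(Q,W),\La)$.

\begin{lema}\label{potential}
\begin{itemize}
\item[(a)] Let $\Ga$ be a model over $\La$, and let $(\widetilde Q,\widetilde W,F)$ have unfrozen part $(Q,W)$. Let $G=G(\widetilde Q,\widetilde W,F)\to\Ga$ be a morphism lifting the projection $k\widetilde Q\to\La$. If $S\lten_G\Ga\to S$ is invertible for each simple $\La$-module $S$, then $y_W$ is a fundamental class of $\Ga$.
\item[(b)] If $\partial W$ is complete, then $\La=\Jac(Q,W)$ and $y_W$ is a fundamental class of $\widehat G(Q,W)$.
\end{itemize}
\end{lema}

\begin{proof}
(a) The map $G\to\La$ factors through $G(Q,W)$, so $\eta=\sum_{i\notin F_0}e_i\ten t_i\in\HH_3(G,\La)$ has image $y_W$ in $\HH_3(\La)$. Its component in $\Tor^G_3(S_i,DS_i)$ is nonzero since $P_4(G)=0$. By hypothesis this space maps isomorphically to $\Tor_3^\Ga(S_i,DS_i)$. So $\eta$ maps to an orientation of $\Ga$.

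(b) By Nakayama's lemma, the $\partial_aW$ and $I$ generate the same closed ideal of the complete path algebra. Over $G(Q,W)$ as well as over its completion, the kernel of the projective cover of $S_i$ is freely generated by the arrows ending at $i$. So (a) applies to $G(Q,W)\to\widehat G(Q,W)$.
\end{proof}

\subsection{Closed classes}

We say that $y\in\HH_3(\La)$ is \emph{closed} if $\BB y=0$. Part (c) below is close to \cite[Theorem C]{T}; its first two steps also appear in \cite[section 2]{H}.

\begin{prop}\label{closed}
\begin{itemize}
\item[(a)] The classes $y_W$ are closed.
\item[(b)] A bimodule 3-CY model has a closed fundamental class.
\item[(c)] In Proposition~\ref{model}(a), suppose that $R[2]\simeq DR$ in $\Dd(R^e)$. Then $(\Cc,T)$ has a closed fundamental class.
\end{itemize}
\end{prop}

\begin{proof}
Let $G$ be either $G(Q,W)$ or a model. The map $\HH_4(G)\to\HH_4(\La)$ factors through $\HH_4(G,\La)=0$. Since $\BB$ is functorial, every class in the image of $\HH_3(G)$ is closed.

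(a) The class $y_W$ is the image of $\nabla(\sum_it_i)$.

(b) We have $\HH_3(\Ga,Y)=\Hom_{\Dd(\Ga^e)}(\RHom_{\Ga^e}(\Ga,\Ga^e)[3],Y)$. The given isomorphism is thus a class in $\HH_3(\Ga)$, and its image in $\HH_3(\Ga,\La/\rad\La)$ has no zero component.

(c) We show that $\Ga$ is bimodule 3-CY. The homology of $\Ga^e$ is finite dimensional in each degree, so $\Ga$ has a minimal resolution over $\Ga^e$. Its terms are counted by the spaces $\Ext_\Ga^p(S,S')$, hence $\Ga\in\per\Ga^e$. Also $\Ga\ten_k\Ga\to\Hom_k(D\Ga,\Ga)$ is a quasi-isomorphism, so $\RHom_{\Ga^e}(\Ga,\Ga^e)\simeq\RHom_\Ga(D\Ga,\Ga)$.

The hypothesis gives $\tau_{\geq2}R\simeq D\Ga[-2]$ in $\Dd(\Ga^e)$. The module $D\Ga$ is a homotopy colimit of objects of $\Db\Ga$, so $\RHom_\Ga(D\Ga,R)=0$. The triangle $\Ga\to R\to D\Ga[-2]\to\Ga[1]$ now yields isomorphisms of bimodules
\[\RHom_\Ga(D\Ga,\Ga)\simeq\RHom_\Ga(D\Ga,D\Ga)[-3]\simeq\Ga[-3].\qedhere\]
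\end{proof}

\section{Main Theorem}

\subsection{Statement of the main result}

We will use the following condition on a finite dimensional algebra $\La$.

\medskip
\hspace{.5cm}(G) There is a grading $\La=\bigoplus_{n\geq0}\La_n$ with $\HH_3(\La_0)=0$.

\medskip
The vanishing holds if $\La_0$ has global dimension at most 2, since its projective dimension as a bimodule is then at most 2. So (G) holds for positively graded algebras, where $\La_0$ is semisimple, and for $\Pi_3(A)$.

\begin{thma}\label{main}
Let $\Cc$ and $\Cc'$ be 2-CY categories with cluster-tilting objects $T$ and $T'$, both having endomorphism algebra $\La$. Let $y,y'\in\HH_3(\La)$ be fundamental classes of $(\Cc,T)$ and $(\Cc',T')$. There is a triangle equivalence $\Cc\simeq\Cc'$ taking $T$ to $T'$ in each of the following cases.
\begin{itemize}
\item[(a)] We have $y=y'$.
\item[(b)] The characteristic is zero, $y$ is closed, and $y-y'\in\BB(\HH_2(\La))$.
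\item[(c)] The characteristic is zero, $y$ and $y'$ are closed, and $\La$ satisfies (G).
\end{itemize}
In particular, suppose that the characteristic is zero, that $y$ is closed, and that $\La\simeq\Pi_3(A)$ for an algebra $A$ of global dimension at most 2. Then $\Cc\simeq\Cc_A$.
\end{thma}

We prove more precisely that any two models $\Ga$ and $\Ga'$ with fundamental classes $y$ and $y'$ as in (a), (b) or (c) are quasi-isomorphic. This suffices by Proposition~\ref{model}. The last assertion is (c) for $\Ga'=\mathbf{\Pi}_3(A)$, in view of Proposition~\ref{closed}(b). Case (a) occupies subsections 3.2 and 3.3, and the other cases are reduced to it in subsection 3.4.

\subsection{The two-term truncation}

For a resolved model $\Ga$ we put $\Ga_{(n)}=\Ga/(\Ga^{<-n}+d\Ga^{-n-1})$.

\begin{prop}\label{twoterm}
If two resolved models $\Ga$ and $\Ga'$ over $\La$ share a fundamental class, there is an isomorphism of dg algebras $\Ga_{(1)}\simeq\Ga'_{(1)}$ which is the identity on $kQ$.
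\end{prop}

\begin{proof}
The dg algebra $\Ga_{(1)}$ is given by the $kQ$-bimodule $X=\Ga^{-1}/d\Ga^{-2}$ and the surjection $d:X\to I$. By the Leibniz rule, $(dx)x'=x(dx')$ in $X$. Hence $IX=XI$ and $I\cdot\Ker d=0$. The first equality gives $X/IX=N_\Ga$. By the second, the multiplication $I\ten_{kQ}X\to IX$ factors through $I\ten_{kQ}I$, which equals $I^2$ because $kQ$ is hereditary. We get a surjection $I^2\to IX$ which is a section of $d$. So $d:IX\to I^2$ is bijective, and $X$ is the fibre product
\[X=N_\Ga\times_KI.\]

It remains to find an isomorphism $N_\Ga\simeq N_{\Ga'}$ over $K$. By Proposition~\ref{relations} we may regard $\pi_\Ga$ and $\pi_{\Ga'}$ as surjections $r,r':\Tr\La\to K$ whose difference factors through a projective. As $r'$ is onto, $r-r'=r'h$ for an endomorphism $h$ of $\Tr\La$ which factors through a projective. By $(*)$ the map $h$ is nilpotent. So $1+h$ is invertible, and $r=r'(1+h)$.
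\end{proof}

\subsection{Construction of a quasi-isomorphism}

Suppose that no arrow of $Q$ starts or ends at the vertex $i$. By Proposition~\ref{relations}, the minimal resolution of $S_i$ over $\Ga$ is the cone of a map $e_i\Ga[2]\to e_i\Ga$, and similarly on the left. Hence $e_i\Ga e_j$ and $e_j\Ga e_i$ are acyclic for $j\neq i$, and $e_i\Ga e_i$ is quasi-isomorphic to $k[t]$ with $t$ of degree $-2$. This factor splits off from both models and contributes nothing to $\HH_3(\La)$. So we may assume that $Q$ has no such vertex, and Theorem~\ref{main}(a) follows from Proposition~\ref{twoterm} and the next result.

\begin{prop}\label{lift}
Let $\Ga$ and $\Ga'$ be resolved models over $\La$, and assume that every vertex of $Q$ meets an arrow. Any isomorphism $\Ga_{(1)}\simeq\Ga'_{(1)}$ which is the identity on $kQ$ lifts to a quasi-isomorphism $\Ga\to\Ga'$.
\end{prop}

The proof consists of two lemmas.

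\begin{lema}
The isomorphism lifts to a morphism of dg algebras $f:\Ga\to\Ga'$.
\end{lema}

\begin{proof}
The tower $(\Ga'_{(n)})_n$ stabilizes to $\Ga'$ in each degree. So it is enough to lift a morphism $f_n:\Ga\to\Ga'_{(n)}$ to $\Ga'_{(n+1)}$ for $n\geq1$. The kernel of $\Ga'_{(n+1)}\to\Ga'_{(n)}$ is
\[L=(\Ga'^{-n-1}/d\Ga'^{-n-2}\to d\Ga'^{-n-1}).\]
Its only homology is the $\La$-bimodule $H=H^{-n-1}\Ga'$, in degree $-n-1$. We have $L^2=0$: for $n\geq2$ by degrees, and for $n=1$ because $dx\cdot dx'=d(x\,dx')$ vanishes in $\Ga'_{(2)}$. Thus $L$ is a dg $\Ga$-bimodule through $f_n$.

Lift $f_n$ to a morphism $g$ of graded $l$-algebras. Then $dg-gd$ is a cocycle of degree 1 in the complex of $l$-linear derivations from $\Ga$ to $L$. This complex is $\Hom_{\Ga^e}(\Ga\ten_lU\ten_l\Ga,L)$, and the first argument is cofibrant, so we may replace $L$ by $H[n+1]$. Its first cohomology is therefore
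\[H^{n+3}\Hom_{\La^e}(P(\Ga),H),\]
which vanishes by Lemma~\ref{complex} because $n+3\geq4$. Hence $dg-gd=d\theta-\theta d$ for a derivation $\theta:\Ga\to L$ of degree 0. The map $g-\theta$ commutes with $d$, and it is multiplicative since $L^2=0$.
\end{proof}

\begin{lema}
The morphism $f$ is a quasi-isomorphism.
\end{lema}

\begin{proof}
Let $S$ and $S'$ be simple $\La$-modules, and let $Z$ be the cone of $S\lten_\Ga\Ga'\to S$ in $\Dd\Ga'$. There is a long exact sequence
\[\Ext^p_{\Ga'}(Z,S')\to\Ext^p_{\Ga'}(S,S')\xrightarrow{f^*}\Ext^p_\Ga(S,S')\to\Ext^{p+1}_{\Ga'}(Z,S').\]
As a complex, $Z\simeq S\lten_\Ga\Cone(f)[1]$. Since $H^0f$ and $H^{-1}f$ are bijective, the homology of $Z$ lies in degrees $\leq-3$. So $f^*$ is injective for $p\leq2$. By Proposition~\ref{relations} its source and target have the same dimension for all $p$, and they vanish for $p>3$.

We claim that $\Ext^3_\Ga(S,S')$ is spanned by products of classes of degrees 1 and 2 between simple modules. By \eqref{duality} we may assume $S'=S$. By the hypothesis on $Q$ there is a non split exact sequence
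\[0\to S\to M\to S''\to0\quad\text{or}\quad0\to S''\to M\to S\to0\]
with $S''$ simple. In the first case, $\Ext^3_\Ga(S,S)\to\Ext^3_\Ga(S,M)$ is dual to the zero map $\Hom_\La(M,S)\to\Hom_\La(S,S)$. So the connecting map $\Ext^2_\Ga(S,S'')\to\Ext^3_\Ga(S,S)$ is onto. In the second case $\Ext^2_\Ga(S'',S)\to\Ext^3_\Ga(S,S)$ is onto for the dual reason. This proves the claim.

Since $f^*$ respects products, it is bijective for all $p$. Hence $\RHom_{\Ga'}(Z,S')=0$ for all $S'$. If $Z$ were nonzero, its top homology would have a simple quotient, so $Z=0$. Thus $S\lten_\Ga\Cone(f)=0$ for all $S$, and Nakayama's lemma applied to the top homology gives $\Cone(f)=0$.
\end{proof}

\begin{rema}
If $\La$ is hereditary, then $\HH_3(\La)=0$, and Theorem~\ref{main}(a) gives the recognition theorem of \cite{KR2}. If $T[2]\simeq T$, then $H^{-1}\Ga=0$ and $X=I$ in subsection 3.2. So Proposition~\ref{lift} shows that $\La$ determines $\Cc$, as was proved in \cite{JM} by a different obstruction theory.
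\end{rema}

\subsection{Action of the automorphism group}

We now show that in case (b) the classes $y$ and $y'$ are conjugate under an automorphism of $\La$. The open orbit argument is the one of Mather \cite{M}.

\begin{lema}\label{cap}
Let $y$ be a fundamental class of a model over $\La$. Every element of $\HH_2(\La)$ has the form $\iota_\xi y$ for some derivation $\xi$ of $\La$.
\end{lema}

\begin{proof}
Let $\Omega=\Ker(P_0\to\La)$, and identify $N_\Ga$ with $\Tr\La$ so that $\pi_\Ga$ represents $y$. By \eqref{AB}, an element of $\HH_2(\La)=\Tor_1^{\La^e}(\La,\Omega)$ is represented by a map $\phi:N_\Ga\to\Omega$. The composite $P_2\to N_\Ga\to\Omega\subset P_0$ is a 2-cocycle of $\Hom_{\La^e}(P,P_0)$. It is a coboundary, since $H^2(P^\vee)=0$ and $P_0$ is projective. Thus $\phi=g\pi_\Ga$ for some $g:P_1\to P_0$. As $\pi_\Ga$ is onto, $g$ maps $K$ to $\Omega$. So $g$ induces a map $\Omega\to\La$, and hence a class $\xi\in\HH^1(\La)$. Up to sign, the cap product with $\xi$ is the map $\Tor_1^{\La^e}(\La,K)\to\Tor_1^{\La^e}(\La,\Omega)$ induced by $g$. It sends $y$ to the class of $\phi$.
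\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b) and (c)]
(b) Let $\mathbb G$ be the identity component of the algebraic group of automorphisms of $\La$. In characteristic zero its Lie algebra consists of all derivations. It acts rationally on the finite dimensional space $\mathcal Z$ of closed classes in $\HH_3(\La)$. By (F1) a derivation $\xi$ acts on $\mathcal Z$ by $\BB\iota_\xi$. So $\mathbb G$ acts trivially on $\mathcal Z/\BB(\HH_2(\La))$, and it preserves the affine space $\mathbb A=y+\BB(\HH_2(\La))$.

By Lemma~\ref{cap}, the orbits of $y$ and of $y'$ have tangent space $\BB(\HH_2(\La))$. Both are therefore open in $\mathbb A$, and they coincide because $\mathbb A$ is irreducible. So we can change the identification $H^0\Ga=\La$ by an automorphism to achieve $y=y'$, and apply (a).

(c) The grading of $\La$ induces one on $\HH_3(\La)$, whose degree zero part is $\HH_3(\La_0)=0$. Let $\xi$ be the derivation which multiplies $\La_n$ by $n$. The homogeneous components of a closed class are closed, and if $z$ is closed of degree $n>0$, then $nz=\BB\iota_\xi z$ by (F1). Hence $\mathcal Z=\BB(\HH_2(\La))$ and (b) applies.
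\end{proof}

\section{2-Calabi-Yau categories associated with potentials}

By Theorem~\ref{main}(a) and Lemma~\ref{potential}(b), we have $\Cc\simeq\Cc_{(Q,W)}$ as soon as $y_W$ is a fundamental class of $(\Cc,T)$. Indeed $\partial W$ is then complete, by Proposition~\ref{relations}. We apply this remark in two ways.

\subsection{The theorem of \cite{ART} without gradings}

Dg descriptions of stable categories related to the next theorem can be found in \cite{KaY} and \cite{KL}.

\begin{thma}\label{frozen}
Let $\Ee$ be a $\Hom$-finite Krull-Schmidt Frobenius category whose stable category is 2-CY, and let $T\in\Ee$ be cluster-tilting. Suppose that $\tLa=\End_\Ee(T)$ is presented, by its quiver and an admissible ideal, as the frozen Jacobian algebra of $(\widetilde Q,\widetilde W,F)$, where $F_0$ corresponds to the projective summands of $T$. Let $(Q,W)$ be the unfrozen part. Then $y_W$ is a fundamental class of $(\underline\Ee,T)$, and $\underline\Ee\simeq\Cc_{(Q,W)}$.
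\end{thma}

\begin{proof}
Enhance $\underline\Ee$ by the Drinfeld quotient of the dg category of bounded complexes over $\Ee$ by the acyclic complexes and the complexes of projectives. With $R$ and $\Ga$ as in Proposition~\ref{model}, we get morphisms $G=G(\widetilde Q,\widetilde W,F)\to\tLa\to\Ga$. We check the hypothesis of Lemma~\ref{potential}(a) at a vertex $i\notin F_0$.

The object $S_i\lten_G\tLa$ is, up to signs, the complex
\[e_i\tLa\xrightarrow{(b)}\bigoplus_{s(b)=i}e_{t(b)}\tLa\xrightarrow{(a^{-1}\partial_b\widetilde W)}\bigoplus_{t(a)=i}e_{s(a)}\tLa\xrightarrow{(a)}e_i\tLa,\]
where $a^{-1}$ removes a leftmost arrow $a$ and kills the other paths. It has $H_0=S_i$ and $H_1=0$, because $\tLa=H^0G$. By \cite[Proposition 1.2]{ART}, the minimal projective resolution of $S_i$ has the same four terms, and it comes from an acyclic complex in $\add T$. So the middle map is a projective cover of the second syzygy, and its kernel is the image of a radical monomorphism $u$ from $e_i\tLa$. Then $(b)=u\lambda$ for an endomorphism $\lambda$ of $e_i\tLa$. It is invertible, since arrows do not lie in $\rad^2\tLa$. Hence $S_i\lten_G\tLa\simeq S_i$.

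As this resolution comes from an acyclic complex, $S_i\lten_{\tLa}R=0$. Therefore
\[S_i\lten_{\tLa}\Ga\simeq(S_i\lten_{\tLa}\tau_{\geq2}R)[-1].\]
The left side lies in degrees $\leq0$. The right side lies in degrees $\geq0$, because $S_i$ has projective dimension 3. So both are equal to $S_i\ten_{\tLa}H^0\Ga=S_i$.
\end{proof}

Of the conditions (H1)--(H4) of \cite{ART}, only (H1) was used. When all four hold, the degree zero part $A$ of $\End_{\underline\Ee}(T)$ has global dimension at most 2, and $(Q,W)$ is the quiver with potential built from its minimal relations \cite[Proposition 3.3 and the proof of Proposition 3.12]{ART}. Then $\mathbf\Pi_3(A)$ is quasi-isomorphic to $G(Q,W)$ \cite[Theorem 6.10]{K2}, which is a model with fundamental class $y_W$. We recover the equivalence $\underline\Ee\simeq\Cc_A$ of \cite[Theorem 3.1]{ART}, in every characteristic.

\subsection{Amiot's questions}

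\begin{thma}\label{amiot}
Let $k$ have characteristic zero. Let $T$ be a cluster-tilting object in a 2-CY category $\Cc$, and let $\La=\End_\Cc(T)=kQ/I$.
\begin{itemize}
\item[(a)] If $\La$ satisfies (G), then $\La\simeq\Jac(Q,W)$ for some potential $W$.
\item[(b)] If a fundamental class of $(\Cc,T)$ vanishes in $\HC_3(\La)$, for instance if $\HC_3(\La)=0$, then $\Cc\simeq\Cc_{(Q,W)}$ for some potential $W$.
\end{itemize}
\end{thma}

The proof uses an approximate form of the noncommutative Poincar\'e lemma. Given degrees $|a|\geq0$ for the arrows and an almost closed family $r$, let $r_a^{(n)}$ be the component of $r_a$ of degree $n-|a|$.

\begin{lema}\label{poincare}
Suppose that $r^{(0)}=0$, and put $W=\sum_{n>0}\frac1n\sum_a|a|\,a\,r_a^{(n)}$. If $\sum_a[a,r_a]=0$, then $\partial W=r$. If $I$ is homogeneous, then $\partial_bW\equiv r_b$ modulo $\mm I+I\mm$ for every arrow $b$.
\end{lema}

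\begin{proof}
Define a linear map on $kQ$ by $\Phi_b(p)=\sum_{p=ubv}|u|\,vu$ for paths $p$. If $aw$ is a cycle of degree $n$, then
\[\Phi_b(aw-wa)=|a|\sum_{w=ubv}vau-\delta_{ab}|w|\,w=|a|\,\partial_b(aw)-\delta_{ab}\,n\,w.\]
Let $o_n=\sum_a[a,r_a^{(n)}]$ be the component of degree $n$ of $\sum_a[a,r_a]$. We obtain
\[\partial_bW-r_b=\sum_{n>0}\tfrac1n\Phi_b(o_n),\]
which proves the first claim. If $I$ is homogeneous, then $o_n\in I^2$. For homogeneous $x,x'\in I$ we have
\[\Phi_b(xx')=\sum_{x=ubv}|u|\,vx'u+\sum_{x'=ubv}(|x|+|u|)\,vxu,\]
where the sums run over the terms of $x$ and $x'$. Since $I\subset\mm^2$, one of $u$ and $v$ lies in $\mm$ each time. So $\Phi_b(I^2)\subset\mm I+I\mm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{amiot}]
(a) Choose the idempotents and arrows homogeneous, so that $I$ is homogeneous. Proposition~\ref{relations} provides a complete almost closed family $r$. Each $r^{(n)}$ is almost closed, and $[r^{(0)}]$ lies in $\HH_3(\La_0)=0$. So $r-r^{(0)}$ is still complete. By Lemma~\ref{poincare} there is a potential $W$ whose derivatives lie in $I$ and span $I/(\mm I+I\mm)$. Hence $\La=\Jac(Q,W)$.

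(b) Let $\Xi\to\La$ be a quasi-isomorphism with $\Xi$ resolved. By (F2), the fundamental class $y$ is the class of $\nabla x$ for some $x\in\bigoplus_ie_i\Xi^{-2}e_i$ with $dx\in[\Xi,\Xi]$. Since $\Xi^0=kQ$, we can write $dx=\sum_a[a,\sigma_a]$ with $\sigma_a\in e_{s(a)}\Xi^{-1}e_{t(a)}$. The elements $r_a=d\sigma_a$ lie in $I$ and satisfy $\sum_a[a,r_a]=0$. By Lemma~\ref{poincare}, with all arrows of degree 1, we have $r=\partial W$ for a potential $W$. Then $a^*\mapsto\sigma_a$ and $t_i\mapsto e_ixe_i$ define a morphism $G(Q,W)\to\Xi$. It sends $\nabla(\sum_it_i)$ to $\nabla x$, so $y=y_W$.
\end{proof}

\section{Examples}

In both examples the characteristic is arbitrary. In the first, all fundamental classes are conjugate, so that $\La$ determines $\Cc$. In the second, a parameter which is invisible in $\La$ can be read off from the triangulated category.

\subsection{Potentials made of triangles}

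Let $W=\Delta_1+\dots+\Delta_m$, where the $\Delta_j$ are cycles of length 3 in which no arrow is used twice, within one cycle or between two of them. Assume that $\La=\Jac(Q,W)$ is finite dimensional. The gentle algebras of triangulated surfaces without punctures are of this form \cite{ABCP}.

\begin{prop}
Every 2-CY category having a cluster-tilting object with endomorphism algebra $\La$ is triangle equivalent to $\Cc_{(Q,W)}$.
\end{prop}

\begin{proof}
The relations of $\La$ are the paths of length 2 along the $\Delta_j$. By \cite{Ba}, $\HH_*(\La)$ is computed by a complex with the following basis in degree $n\geq2$: the pairs $(x_1\cdots x_n,p)$, where $x_1\cdots x_n$ winds along some $\Delta_j$ and $p$ is a nonzero path closing it up. The differential sends such a pair to
\[(x_2\cdots x_n,\,px_1)+(-1)^n(x_1\cdots x_{n-1},\,x_np).\]
Consider a pair $(abc,p)$. If $cp=0$, then $p=ap'$, and the boundary of $(abca,p')$ lets us replace the pair by $-(bca,p'a)$. The new pair is zero or has $ap'a\neq0$. So every 3-cycle of the complex is homologous to a combination of pairs $(abc,p)$ with $cp\neq0$. In its boundary, the term $(ab,cp)$ can only be cancelled by a pair $(cab,p_1)$ with $p_1c=cp$. If $p$ is nontrivial, this forces $bp_1=0$, which is excluded. Hence only trivial $p$ occur, and $\HH_3(\La)$ is concentrated in degree 3 for the grading by path length.

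A fundamental class is therefore $[r]$ for a complete family of quadratic relations. For degree reasons $\sum_aar_a=\sum_ar_aa$. So this element is a rotation invariant combination of paths along the $\Delta_j$, that is, $r=\partial(\sum_j\lambda_j\Delta_j)$. Completeness gives $\lambda_j\neq0$. After rescaling one arrow of each $\Delta_j$, the class is $y_W$.
\end{proof}

\subsection{Categories which are not determined by the algebra}

Let $Q'$ be the oriented triangle with double arrows $a_1,a_2$; $b_1,b_2$; $c_1,c_2$. Let
\[W'=a_1b_1c_1+a_2b_2c_2-a_1b_2c_1a_2b_1c_2\]
be the potential of the once punctured torus \cite{LF}. Let $(Q'',W'')$ be a second copy. Form $Q$ from the disjoint union by adding one arrow from a vertex of $Q'$ to a vertex of $Q''$. For $z\in k^\times$ put
\[W_z=W'+zW''.\]
Clearly $\La=\Jac(Q,W_z)$ does not depend on $z$. Rescaling one of two summands which are not quasi-homogeneous is a device from singularity theory, used by Gaffney and Hauser \cite{GH}.

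\begin{thma}\label{counter}
The algebra $\La$ is finite dimensional. A triangle equivalence $\Cc_{(Q,W_z)}\simeq\Cc_{(Q,W_{z'})}$ which preserves the canonical cluster-tilting objects exists only if $z=z'$. If $k$ is uncountable, the categories $\Cc_{(Q,W_z)}$ fall into uncountably many triangle equivalence classes.
\end{thma}

The equivalences here are not assumed to lift to enhancements, so we need an invariant defined by the triangles alone.

Let $T$ be cluster-tilting in a 2-CY category $\Cc$, with connected endomorphism algebra $\La$. Put $V=\rad\La/\rad^2\La$; tensor powers of $V$ are taken over $\La/\rad\La$. A \emph{trace} is a linear form $\tr$ on $\Hom_\Cc(T,T[2])$ obtained from a bimodule isomorphism with $D\La$ by evaluating at 1. For each $i$ choose triangles \eqref{AR}. Let $g$ be the composite $E'\to X\to E$, and let $\delta_i$ be the composite $T_i\to X[1]\to T_i[2]$. The maps $p$, $g$, $u$ are radical by minimality, so they give matrices $\bar p$, $\bar g$, $\bar u$ over $V$. Their matrix product is a tensor $\gamma_i=\bar p\ten\bar g\ten\bar u\in e_iV^{\ten3}e_i$. We put
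\[\kappa=\textstyle\sum_i\tr(\delta_i)\,\gamma_i\in V^{\ten3}.\]

\begin{lema}\label{cubic}
Up to a nonzero scalar, $\kappa$ depends only on the triangulated category $\Cc$ and the object $T$. For $\Cc_{(Q,W)}$ with its canonical cluster-tilting object, it equals $\sum_b(\partial_bW_3)b$, where $W_3$ is the cubic part of $W$.
\end{lema}

\begin{proof}
We have $\delta_ip=0$, so $\delta_i$ is killed by the radical on the right. Two traces differ by a central unit. As $\La$ is connected, this unit is a scalar modulo the radical, and it only rescales $\kappa$.

By uniqueness of minimal approximations, two choices of \eqref{AR} are related by isomorphisms of triangles which are the identity on the target of $p$ and agree on $X$. Let $\lambda$ be the resulting automorphism of the source $T_i$ of $u$, with residue $\bar\lambda\in k^\times$. Then $\gamma_i$ is replaced by $\bar\lambda^{-1}\gamma_i$ and $\delta_i$ by $\lambda[2]\delta_i$. Since $\tr(\lambda[2]\delta_i)=\tr(\delta_i\lambda)=\bar\lambda\tr(\delta_i)$, the tensor $\kappa$ is unchanged.

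Now let $G=G(Q,W)$ and $\Ga=\widehat G(Q,W)$. In what follows we neglect the signs coming from shift conventions, which depend neither on $i$ nor on $W$. The minimal resolution of $S_i$ over $\Ga$ has a filtration $Y_0\subset Y_1\subset Y_2\subset Y_3$ with subquotients
\[e_i\Ga,\qquad\bigoplus_{t(a)=i}e_{s(a)}\Ga[1],\qquad\bigoplus_{s(b)=i}e_{t(b)}\Ga[2],\qquad e_i\Ga[3].\]
Consecutive subquotients are linked by $p=(a)$, $g=(a^{-1}\partial_bW)$ and $u=(b)$. In $\Cc_\Ga$ we have $Y_3=0$, so $\Cone(p)[-1]\simeq\Cone(u)$, and we obtain triangles \eqref{AR}. Thus $\gamma_i=\sum_{s(b)=i}(\partial_bW_3)b$, and $\delta_i$ is the fraction $e_i\Ga\to Y_2\leftarrow e_i\Ga[2]$.

Formula \eqref{H2} applies to $\Ga$ by Proposition~\ref{model}(b). By the description of $\delta_i$, it sends the projection $\varepsilon_i:Y_3\to e_i\Ga[3]$ to the map $S_i\to\Hom_\Cc(T,T[2])$ taking $e_i$ to $\delta_i$. On the other hand, the complex $P(G)$ gives functorial isomorphisms of left $\La$-modules
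\[\Ext^3_\Ga(N,\Ga)\simeq\Ext^3_\Ga(N,\La)\simeq\Ext^3_G(N,\La)\simeq\La\ten_\La DN=DN,\]
the third of which evaluates a cocycle on $\sum_it_i$. They send $\varepsilon_i$ to the linear form with value 1 on $e_i$. By Yoneda's lemma, the resulting isomorphism $\Hom_\La(N,\Hom_\Cc(T,T[2]))\simeq DN$ is composition with a trace. For this trace $\tr(\delta_i)=1$ for all $i$.
\end{proof}

Let $\kappa'$ be the sum of the six rotations of $a_1\ten b_1\ten c_1$ and $a_2\ten b_2\ten c_2$, and define $\kappa''$ in the same way for $Q''$.

\begin{lema}\label{torus}
The algebra $\La'=\Jac(Q',W')$ is finite dimensional. Every automorphism of $\La'$ which is the identity modulo the radical fixes $\kappa'$.
\end{lema}

\begin{proof}
Call a path \emph{straight} if consecutive arrows always have equal indices, and \emph{alternating} if they never do. The relations are $b_1c_1=b_2c_1a_2b_1c_2$ and its images under rotating the letters and exchanging the indices. They give
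\[b_1c_1a_2=b_2c_1a_2\cdot b_1c_2a_2,\qquad b_1c_2a_2=b_1c_1a_2\cdot b_1c_2a_1.\]
So $b_1c_1a_2$ and $b_1c_2a_2$ vanish in the complete algebra. By symmetry, every nonzero path is straight or alternating. Rewriting the two left arrows of a straight path of length 4 shows that it is zero. Rewriting its two middle arrows then shows that alternating paths of length 7 are zero. Hence $\La'$ is finite dimensional.

The relations also give
\[\omega:=a_1b_1c_1=a_2b_2c_2=a_1b_2c_1a_2b_1c_2.\]
Consider the linear form equal to 1 on straight paths of length 3 and on alternating paths of length 6, and to 0 on all other paths. For paths $v$ and $w$ it takes the same value on $vb_1c_1w$ and on $vb_2c_1a_2b_1c_2w$, namely 1 exactly when one of $v,w$ is $a_1$ and the other is trivial. So it vanishes on the ideal of relations, and $\omega\neq0$.

Let $\varphi$ be an automorphism as in the statement. Inner automorphisms fix $\kappa'$, so we may assume that $\varphi$ fixes the idempotents. Its linear part preserves the span of the straight paths of length 2, which is the kernel of $V^{\ten2}\to\rad^2\La'/\rad^3\La'$. The only pure tensors in the span of $a_1\ten b_1$ and $a_2\ten b_2$ are the multiples of these two, and likewise for the other letters. So, after exchanging the indices if necessary, we have $\varphi(x)\equiv\alpha_xx$ modulo paths of length at least 4, with $\alpha_x\in k^\times$, for each arrow $x$.

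Put $\mu_j=\alpha_{a_j}\alpha_{b_j}\alpha_{c_j}$. Replacing one arrow of $a_jb_jc_j$ by a path of length 4 never gives an alternating path. Hence the three expressions for $\omega$ yield
\[\varphi(\omega)=\mu_1\omega=\mu_2\omega=\mu_1\mu_2\omega.\]
So $\mu_1=\mu_2=1$, and $\varphi$ fixes $\kappa'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
A path of $Q$ uses the connecting arrow at most once, so $\La$ is finite dimensional by Lemma~\ref{torus}. By Lemma~\ref{cubic}, the invariant of $\Cc_{(Q,W_z)}$ is the line spanned by $\kappa'+z\kappa''$. An equivalence preserving the canonical objects gives an automorphism of $\La$ which takes this line to the one spanned by $\kappa'+z'\kappa''$. Every symmetry of $Q$ fixes the ends of the connecting arrow, hence all the vertices. So the automorphism is the identity modulo the radical, and it induces automorphisms of the quotients $\Jac(Q',W')$ and $\Jac(Q'',W'')$. By Lemma~\ref{torus} it fixes $\kappa'$ and $\kappa''$. Therefore $z=z'$.

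Now fix $z'$. For each $z$ such that there is a triangle equivalence $\Cc_{(Q,W_z)}\to\Cc_{(Q,W_{z'})}$, choose one, and let $M_z$ be the image of the canonical cluster-tilting object. By the first part, the $M_z$ are pairwise non isomorphic. A rigid object of a 2-CY category with a cluster-tilting object is determined up to isomorphism by its index \cite{DK}, which here lies in $\mathbb Z^6$. So there are only countably many such $z$, and the last assertion follows.
\end{proof}

The categories in Theorem~\ref{counter} all have closed fundamental classes. So condition (G) cannot be omitted from Theorem~\ref{main}(c).

\end{document}
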